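\documentclass[11pt]{amsart}

\usepackage[english]{babel}
\usepackage{amsmath, amsthm, amsfonts, amssymb}

\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Fl}{\mathcal{F}}
\newcommand{\bo}{{\partial \Omega}}
\newcommand{\db}{\overline{\partial}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator*{\osc}{osc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\title{Recovery of complex potentials in rough planar media}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that boundary measurements determine a planar operator
$-\dv(A\nabla\,\cdot\,)+q$, up to a change of variables and a scalar gauge, when
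$A$ is real, measurable and uniformly elliptic and $q$ is a complex-valued
potential in $L^p$ with $p>1$. This contains both the theorem of Astala and
P\"aiv\"arinta and that of Bukhgeim. It implies that one modulation frequency
determines bounded measurable diffusion and absorption coefficients in planar
optical tomography. The proof rests on a formula that recovers the solutions, up
to a common factor, at every interior point.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\mathbb{R}^2=\C$ be a bounded, simply connected Lipschitz
domain, and consider the Dirichlet problem
\begin{align*}
\left\lbrace
\begin{array}{l}
Lu:=-\dv(A\nabla u)+qu=0 \quad \text{in } \Omega,\\
u|_\bo=f.
\end{array}\right.
\end{align*}
We call $(A,q)$ \emph{admissible} if $A$ is a real symmetric measurable matrix
with $K^{-1}I\le A\le KI$ for some $K$, and $q$ is a complex-valued function in
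$L^p(\Omega)$ for some $p>1$. We always extend $(A,q)$ by $(I,0)$ outside
$\Omega$. The boundary measurements are the Cauchy data
\begin{align*}
C_{A,q}=\big\lbrace (u|_\bo,\ A\nabla u\cdot\nu|_\bo):\ u\in H^1(\Omega),\ Lu=0\big\rbrace
\subset H^{1/2}(\bo)\times H^{-1/2}(\bo).
\end{align*}
When the Dirichlet problem is uniquely solvable, this is the graph of the
Dirichlet to Neumann map.

The question is how much of $(A,q)$ can be recovered from $C_{A,q}$. It contains
the problem of Calder\'on \cite{C80}, where $q=0$, and that of Gel'fand
\cite{G54}, where $A=I$. In the plane these two cases were settled by different
methods.

For $q=0$, uniqueness was proved by Nachman \cite{N96} for scalar conductivities
in $W^{2,p}$, by Brown and Uhlmann \cite{BU97} for those in $W^{1,p}$ with $p>2$,
and by Astala and P\"aiv\"arinta \cite{AP06} for bounded measurable ones. Astala,
Lassas and P\"aiv\"arinta \cite{ALP05} treated measurable matrices. Nothing of the
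kind is possible in three dimensions, according to the recent counterexample
\cite{O26}.

For $A=I$, Bukhgeim \cite{B08} proved uniqueness using solutions whose phase has a
critical point. The regularity was lowered to $L^p$ with $p>2$ in \cite{BIY15}, to
$p>4/3$ in \cite{BTW20}, and recently to $p>1$ by C\^arstea and Wang \cite{CW26}
and by Feizmohammadi \cite{F26}. Almost everywhere reconstruction formulas were
given by Astala, Faraco and Rogers \cite{AFR16} for potentials in $H^{1/2}$, and
by Tejero \cite{T18} for potentials in $H^s$ with $s>0$.

A wave in an absorbing medium with discontinuous density is covered by neither
theory. If $A$ is smooth, the problem reduces to the case $A=I$; see \cite{IUY12}
for general operators with smooth coefficients. If $q$ is real and $L$ is
positive, division by a positive solution reduces it to the case $q=0$, as in
\cite{IN95}. Neither reduction is available when $A$ is only measurable and $q$ is
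complex, and we know of no earlier uniqueness theorem in that generality.

In this paper we solve this problem. There are two obvious obstructions to
uniqueness: one can multiply the solutions by a function, and one can change
variables. For a quasiconformal map $F$ with Jacobian $J_F$ we write
\begin{align*}
F_*A=\frac{DF\,A\,DF^{T}}{J_F}\circ F^{-1},\qquad F_*q=\frac{q}{J_F}\circ F^{-1}.
\end{align*}

\begin{theorem}\label{mainTheorem}
Let $(A_1,q_1)$ and $(A_2,q_2)$ be admissible. Then $C_{A_1,q_1}=C_{A_2,q_2}$ if
and only if there are a quasiconformal homeomorphism $F$ of $\C$ and a positive
continuous function $g\in H^1_{loc}(\C)$, with $F(z)=z$ and $g(z)=1$ for
$z\notin\Omega$, such that
\begin{align}\label{gauge}
A_2=F_*(g^2A_1),\qquad q_2=F_*(g\,L_1g).
\end{align}
If $A_1$ and $A_2$ are pointwise proportional, then $F$ can be taken to be the
identity.
\end{theorem}

Here $L_1g$ is taken in the sense of distributions in $\C$, and it is part of
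\eqref{gauge} that it is a function in $L^s$ for some $s>1$. The gauge disappears
in the usual physical models.

\begin{corollary}\label{mainCorollary}
Let $(\sigma_1I,q_1)$ and $(\sigma_2I,q_2)$ be admissible, with the same Cauchy
data. Then $(\sigma_1,q_1)=(\sigma_2,q_2)$ in each of the following cases:

(i) $\sigma_1=\sigma_2$;

(ii) $q_1=q_2$;

(iii) $\im q_1=\im q_2\neq0$ almost everywhere in $\Omega$.

\noindent
Moreover, the Cauchy data of $\dv(\sigma\nabla u)+(k^2n+ik\mu)u=0$ at two positive
frequencies $k$ determine $\sigma$ and the real functions $n,\mu\in L^p(\Omega)$.
\end{corollary}

Case (iii) is frequency-domain optical tomography, where $q=\mu+ik$ with $k>0$
known, and both the diffusion $\sigma$ and the absorption $\mu$ are sought. At
$k=0$ they are not determined \cite{AL98}, unless one imposes structure such as
piecewise constant diffusion and piecewise analytic absorption \cite{H09}.

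Theorem \ref{mainTheorem} comes from a reconstruction formula. Let $A=\sigma I$.
Given $x\in\C$, choose $a$ and $b$ with midpoint $x$, so far apart that
\begin{align}\label{far}
(\sigma,q)=(1,0)\quad\text{outside } B\big(x,|b-a|/16\big).
\end{align}
For each integer $N\ge1$, let $\chi_N\not\equiv0$ be any solution of $L\chi_N=0$ in
$\C$ such that
\begin{align}\label{conditions}
\chi_N=O(|z-a|^{N+1}),\qquad \chi_N=O(|z-b|^{N+1}),\qquad \chi_N=O(|z|^{2N+1})
\end{align}
near $a$, $b$ and $\infty$ respectively. Such solutions exist by a dimension count.
For another solution $u$, consider the flux
\begin{align*}
\Fl_N(u)=\int_a^b\sigma\big(u\,\partial_\nu\chi_N-\chi_N\,\partial_\nu u\big)\,ds .
\end{align*}

\begin{theorem}\label{formulaTheorem}
There are constants $c_N\neq0$ such that
\begin{align*}
\lim_{N\to\infty}\frac{\Fl_N(u)}{c_N}=u(x)
\end{align*}
for every solution $u$ in a neighborhood of the segment $[a,b]$. In particular,
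$\Fl_N(u)/\Fl_N(v)\to u(x)/v(x)$ for any two such solutions with $v(x)\ne0$.
\end{theorem}

The flux is unchanged when the path is deformed, so for solutions in the whole
plane it can be computed outside $\Omega$. There $\chi_N$ is just a harmonic
function that satisfies \eqref{conditions} and has its Cauchy data in $C_{A,q}$.
Thus the quotient is computed from boundary measurements, and it converges at every
point, whatever the discontinuities of $\sigma$.

When $L=-\Delta$, $a=-1$ and $b=1$, we can take $\chi_N=\im\int_0^z(1-t^2)^Ndt$, and
then $\Fl_N(u)=\int_{-1}^1u(t)(1-t^2)^Ndt$. Concentration at a critical point of
the phase is Bukhgeim's idea. To make it survive a measurable $\sigma$, we use
quasiconformal coordinates adapted to the solution. These go back to Bers and
Nirenberg \cite{BN55} and are central in \cite{AP06, A12, LMNN}. We also split off
a mollification of $\sigma$, as in \cite{PPU03}.

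The main difficulty is that adapted coordinates exist only for real-valued
functions. We adapt them to $v=\re(e^{i\theta}\chi_N)$, which solves an equation
with a potential as large as $|q\chi_N/v|$. For most $\theta$ this potential lies
in weak $L^1$, uniformly in $N$. That bound narrowly fails to give a contraction.
We gain the missing small factor from a Liouville theorem, using that $\sigma$ is
nearly constant on most discs whose radius is one wavelength. We do not obtain a
rate of convergence, and we do not treat complex $A$ or partial data.

Section \ref{preliminaries} collects standard tools and constructs $\chi_N$.
Section \ref{phaseAveraging} contains the estimates for $\chi_N$. Theorem
\ref{formulaTheorem} is proved in Section \ref{proofFormula}, and Theorem
\ref{mainTheorem} and its corollary in Section \ref{proofMain}.

\section{Preliminaries}\label{preliminaries}

We write $B_\varrho=B(0,\varrho)$, and $\lambda B$ for the concentric dilate of a
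disc $B$. The Hardy--Littlewood maximal operator over all discs containing a point
is denoted by $M$. The Cauchy transform $\db^{-1}$ maps $L^s$ to $L^{2s/(2-s)}$ for
$1<s<2$. For $r>2$ it maps $L^r(B_1)$ to bounded functions in
$C^{1-2/r}(\C)\cap W^{1,r}_{loc}$. We use the symmetric bilinear form
\begin{align*}
\E(u,v)=\int A\nabla u\cdot\nabla v+q\,u\,v .
\end{align*}
Solutions are weak solutions in $H^1_{loc}$, and they are called \emph{entire} if
they are defined in $\C$. A \emph{scalar operator} has $A=\sigma I$ with
$K^{-1}\le\sigma\le K$ and $q\in L^p$, and $(\sigma,q)=(1,0)$ outside a compact set.

We need three groups of standard facts.

\smallskip
\textbf{(E)} Let $\dv(A\nabla X)=f$ in a disc $B$ of radius $\varrho$, with
$K^{-1}I\le A\le KI$ and $f\in L^s$, $s>1$. There are $r_0>2$ and $\alpha>0$,
depending on $K$ and $s$, such that $X\in W^{1,r_0}_{loc}(B)$ and
\begin{align*}
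\varrho^{\alpha}[X]_{C^\alpha(\frac12B)}+\|\nabla X\|_{L^2(\frac12B)}
\le C\Big(\sup_B|X|+\varrho^{2-2/s}\|f\|_{L^s(B)}\Big).
\end{align*}
See \cite[Chapter 8]{GT} and \cite{M63}. Since $A$ is real, $X$ may be complex. In
particular, solutions of $Lu=0$ are continuous and lie in $W^{1,r_0}_{loc}$, and if
they converge in $L^2_{loc}$ then they converge locally uniformly and in
$H^1_{loc}$. On a sufficiently small disc, $L:H^1_0\to H^{-1}$ is invertible, and
the solution with boundary value $1$ has no zeros.

\smallskip
\textbf{(W)} A weight $\omega$ in the Muckenhoupt class $A_\infty$ satisfies, for
some $\kappa,s>1$, all discs $B$ and all measurable $E\subset B$,
\begin{align}\label{weights}
c\Big(\frac{|E|}{|B|}\Big)^{\kappa}\le\frac{\omega(E)}{\omega(B)}
\le C\Big(\frac{|E|}{|B|}\Big)^{1/\kappa},\qquad
\Big(\frac1{|B|}\int_B\omega^s\Big)^{1/s}\le C\frac{\omega(B)}{|B|}.
\end{align}
The class $A_1\subset A_\infty$ is closed under sums. It contains $|z-z_0|^{\eta-2}$
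for $0<\eta\le2$, and $(Mf)^\beta$ for $0<\beta<1$ whenever $0\not\equiv Mf<\infty$
almost everywhere. See \cite[Chapter V]{S93}.

\smallskip
\textbf{(Q)} If $\tilde A$ is real, symmetric and uniformly elliptic with
$\det\tilde A=1$, there is a quasiconformal homeomorphism $\phi$ of $\C$ with
$\phi_*\tilde A=I$. Such maps preserve $H^1_{loc}$, and $u\circ\phi^{-1}$ solves the
equation with coefficients $(\phi_*A,\phi_*q)$. With constants depending only on
the distortion, $\phi$ and $\phi^{-1}$ are quasisymmetric and their Jacobians lie
in $A_\infty$. Hence images of discs are comparable to discs, ratios of diameters
of nested discs are distorted by at most a power, and $\phi_*$ preserves
$A_\infty$. It also maps compactly supported $L^p$ functions into $L^s$ for some
$s>1$. Normalized maps of bounded distortion form a compact family, and they tend
locally uniformly to the identity if their Beltrami coefficients tend to zero in
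measure. See \cite[Chapters 3, 5, 13 and 16]{AIM09}.

\smallskip
Let $u$ and $\chi$ be solutions in a simply connected open set. The field
$J=uA\nabla\chi-\chi A\nabla u$ is divergence free and lies in $L^{r_0}_{loc}$, so
there is a continuous function $S$ with $\nabla S=(J_2,-J_1)$. The precise meaning
of the flux from $a$ to $b$ is $S(b)-S(a)$. Under a quasiconformal change of
variables $\phi$, the function $S$ becomes $S\circ\phi^{-1}$.

\begin{lemma}\label{existence}
For a scalar operator satisfying \eqref{far} and for each $N$, there is a nonzero
entire solution satisfying \eqref{conditions}.
\end{lemma}

\begin{proof}
Let $V$ be the span of $\log|z|$, $z^j$ and $\bar z^j$, for $1\le j\le2N+1$. Let
$\eta$ be smooth, equal to $1$ near infinity, and equal to $0$ on a large disc
containing the origin, outside which $L=-\Delta$. On the space $H^1(\widehat\C)$ of
the Riemann sphere, $\E$ is a compact perturbation of a coercive form. Therefore
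\begin{align*}
V\oplus H^1(\widehat\C)\to H^{-1}(\widehat\C),\qquad (f,w)\mapsto Lw-\Delta(\eta f),
\end{align*}
is Fredholm of index $4N+3$. For $(f,w)$ in the kernel, $w$ is bounded near
infinity. So the functions $\eta f+w$ form a space of dimension at least $4N+3$ of
entire solutions with growth $O(|z|^{2N+1})$. They are harmonic near $a$ and $b$,
and vanishing to order $N+1$ at both points is a system of $4N+2$ linear
conditions.
\end{proof}

\begin{lemma}\label{angle}
Let $\mu$ be a finite measure and $\chi$ a measurable complex function. There is an
angle $\theta$ such that, with an absolute constant $C$,
\begin{align*}
\mu\big\lbrace|\re(e^{i\theta}\chi)|<y\,|\chi|\big\rbrace\le Cy\,\|\mu\|
\quad\text{for all } y>0.
\end{align*}
\end{lemma}

\begin{proof}
Push the restriction of $\mu$ to $\{\chi\ne0\}$ forward to the circle
$\mathbb{R}/\pi\mathbb{Z}$ by $\pi/2-\arg\chi$. The set in question is mapped into
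the arc of center $\theta$ and radius $\pi y/2$. By the weak type $(1,1)$
inequality, the maximal function of the image measure is at most $C\|\mu\|$ at some
$\theta$.
\end{proof}

\section{Phase averaging}\label{phaseAveraging}

In this section and the next, $L$ is a scalar operator. After a similarity we have
$a=-1$, $b=1$ and $x=0$, and $(\sigma,q)=(1,0)$ outside $B_{1/8}$. We take $N$
large, and all constants are independent of $N$. Put
\begin{align*}
P(t)=1-t^2,\qquad \ell(t)=\frac{1}{N|t|+\sqrt N},\qquad Q_t=B(t,\ell(t)).
\end{align*}
For $|t|\le1/2$, the number $\ell(t)$ is the local wavelength of $P^N$. From
$|1/\ell(t)-1/\ell(t')|\le N|t-t'|$ and $N\ell^2\le1$ we get
\begin{align}\label{wavelength}
\frac1{1+d}\le\frac{\ell(t')}{\ell(t)}\le1+\sqrt d,\qquad d=\frac{|t-t'|}{\ell(t)} .
\end{align}

\subsection{The angle and the coordinates}

Let $\lambda_N=\log\log N$, let $\sigma_N$ be the mollification of $\sigma$ at scale
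$1/\lambda_N$, and let $\tau_N=\sigma/\sigma_N$. Then $\sigma_N=1$ outside
$B_{1/7}$, $|\nabla\log\sigma_N|\le C\lambda_N$ and $\|\tau_N-1\|_{L^1}\to0$.
Consider the quasiconformal maps $\phi$ of $\C$ that fix $\pm1$ and whose Beltrami
coefficient has modulus at most $|\tau_N-1|/(\tau_N+1)$. By (Q), they tend to the
identity on compact sets, uniformly over this class. Fix $\epsilon_N\to0$ so slowly
that
\begin{align*}
\|\tau_N-1\|_{L^1}+N^{-1/4}+\sup_\phi\,\sup_{z\in B_1}|\phi(z)-z|=o(\epsilon_N).
\end{align*}
The exceptional set
\begin{align*}
\Sigma_N=\big\lbrace z\in B_1:\ M(\tau_N-1)(z)>\epsilon_N\ \text{ or }\ |z|<\epsilon_N\big\rbrace
\end{align*}
then satisfies $|\Sigma_N|\to0$.

Let $w_N\ge1+|q|$ be weights whose $A_1$ constants and masses $w_N(B_1)$ are
bounded. One example is the fixed weight
\begin{align}\label{firstWeight}
w=1+(M|q|^{p_0})^{1/p_0},\qquad 1<p_0<p,
\end{align}
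and we will need another later. By \eqref{weights}, $w_N(\Sigma_N)\to0$. We choose
$\theta=\theta_N$ by applying Lemma \ref{angle} to $\chi_N$ and the measure
\begin{align}\label{measure}
w_N\Big(1_{B_1}+\frac{1_{\Sigma_N}}{w_N(\Sigma_N)}\Big)\,dz,
\end{align}
and we set $v=\re(e^{i\theta}\chi_N)$. Note that $v\not\equiv0$. Otherwise the lemma
would give $\chi_N=0$ in $B_1$, and hence everywhere, since $\chi_N$ is harmonic
outside $\overline B_{1/8}$.

Let $\tilde A$ be the symmetric matrix with eigenvalue $\tau_N$ in the direction of
$\nabla v$ and $1/\tau_N$ in the orthogonal direction. Put $\tilde A=I$ where
$\nabla v=0$. Let $\phi$ satisfy $\phi_*\tilde A=I$ and fix $\pm1$. It belongs to
the class above, and it is conformal outside $\overline B_{1/7}$. With
$\psi=\phi^{-1}$ we define
\begin{gather*}
X=\chi_N\circ\psi,\qquad U=v\circ\psi,\qquad \gamma=\sigma_N\circ\psi,\\
\hat A=\phi_*(\sigma I),\qquad \hat q=\phi_*q,\qquad \omega=\phi_*w_N .
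\end{gather*}
Since $\sigma\nabla v=\sigma_N\tilde A\nabla v$, we have
\begin{align}\label{equations}
\dv(\hat A\nabla X)=\hat qX,\qquad |\hat q|\le\omega,\qquad \hat A\nabla U=\gamma\nabla U .
\end{align}
Outside $B_{1/6}$ we have $(\hat A,\hat q,\gamma)=(I,0,1)$, and $X$ satisfies
\eqref{conditions}. The weights $\omega$ satisfy \eqref{weights} uniformly, and
$\omega(B_1)$ is bounded above and below. Thus
\begin{align}\label{cellMass}
cN^{-2\kappa}\le\omega(Q_t)\le CN^{-1/\kappa},\qquad |t|\le1/2 .
\end{align}
By (E) and \eqref{weights}, on every disc $B\subset B_1$ of radius $\varrho$,
\begin{align}\label{localX}
\varrho^{\alpha}[X]_{C^\alpha(\frac12B)}+\|\nabla X\|_{L^2(\frac12B)}\le C\sup_B|X| .
\end{align}

We take the exponent $s$ in \eqref{weights} so close to $1$ that $D\psi$ is bounded
in $L^r(B_1)$, where $r=2s/(2-s)>2$. Then $\|\nabla\log\gamma\|_{L^r}\le C\lambda_N$.
By \eqref{equations},
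\begin{align*}
\Delta U=f-\nabla\log\gamma\cdot\nabla U,\qquad |f|\le K\omega|X|\,1_{B_{1/6}} .
\end{align*}
In particular $U\in W^{2,s}_{loc}$. As $U$ is real, $|\nabla U|=2|\partial U|$, so we
may write $\db\partial U=f/4+\beta\,\partial U$ with
$|\beta|\le|\nabla\log\gamma|$. The function $h=\db^{-1}\beta$ satisfies
\begin{align}\label{hBound}
\|h\|_{L^\infty}+[h]_{C^{1-2/r}}+[\log\gamma]_{C^{1-2/r}}\le C\lambda_N .
\end{align}
The amplitude $m=e^{-h}P^{-N}\partial U$ is bounded near $\pm1$ and $\infty$, by
\eqref{conditions}, and $\db m=e^{-h}P^{-N}f/4$. Liouville's theorem gives a
constant $R=R_N$ such that
\begin{align}\label{amplitude}
\partial U=e^hP^Nm,\qquad m=R+E,\qquad E=\tfrac14\,\db^{-1}\big(e^{-h}P^{-N}f\big).
\end{align}

We measure the amplitude by
\begin{align*}
\|m\|_*=\sup_{t\in\C}\Big(\frac1{|Q_t|}\int_{Q_t}|m|^r\Big)^{1/r},\qquad G=\|m\|_* .
\end{align*}
Since $U\not\equiv0$ and $U(1)=0$, we have $0<G<\infty$. By the Vitali covering
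lemma, this norm also controls the $L^r$ average over any disc of radius $\varrho$
on which $\ell\le C\varrho$. Finally, for $|t|\le1/2$ we put
\begin{align*}
W=\ell\,|e^hP^N|,\qquad Y=|X|/W .
\end{align*}
By \eqref{wavelength} and \eqref{hBound}, $W$ is comparable to $W(t)$ on $Q_t$.

\subsection{The error term}

Our aim is to show that $E$ is negligible compared with $R$. We first use the zeros
at $\pm1$ to bound the real function $U$.

\begin{lemma}\label{poincare}
We have $|U|\le CGW$ on $\overline B_{1/2}$. Consequently, for all $y>0$,
\begin{align}\label{weakType}
\omega\{Y>y\}\le\frac{CG}{y},\qquad
\omega\big(\phi(\Sigma_N)\cap\{Y>y\}\big)\le C\,w_N(\Sigma_N)\frac Gy .
\end{align}
\end{lemma}

\begin{proof}
By symmetry we may suppose that $t=t_1+it_2$ with $t_1,t_2\ge0$. Join $t$ to
$t_1+t_2$ by a segment, continue along the real axis to $1$, and parametrize this
path by arclength $\xi$. The point with parameter $\xi$ has modulus comparable to
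$|t|+\xi$. Since
\begin{align*}
\nabla|P|^2(t)=4\big(-t_1(1-|t|^2),\ t_2(1+|t|^2)\big),
\end{align*}
the derivative of $\log|P|$ along the path is at most $-c(|t|+\xi)$.

Write $\ell=\ell(t)$, and cover the path by the discs $D_j$ of radius $\ell$
centered at the points $\xi=j\ell$. On $D_j$ we have $|P'|\le C(|t|+(j+1)\ell)$, so
\begin{align*}
\frac{|P|}{|P(t)|}\le1-c\,j\ell\,(|t|+j\ell)+C\ell\,\big(|t|+(j+1)\ell\big).
\end{align*}
As $3/4\le N\ell(|t|+\ell)\le1$, this gives $|P|^N\le Ce^{-cj}|P(t)|^N$ on $D_j$. By
\eqref{hBound}, $|h-h(t)|\le o(1)(j+1)$ there. Also $\ell(t')\le C\ell$ for
$t'\in D_j$. Morrey's inequality and \eqref{amplitude} now yield
\begin{align*}
\osc_{D_j}U\le C\ell\Big(\frac1{|D_j|}\int_{D_j}|\nabla U|^r\Big)^{1/r}
\le Ce^{-cj/2}\,G\,W(t).
\end{align*}
Summing in $j$ and using $U(1)=0$ proves the first claim.

It follows that $|U|<CG|X|/y$ on $\{Y>y\}$. Since
$\psi(\overline B_{1/2})\subset B_1$, both estimates in \eqref{weakType} follow from
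the choice of $\theta$ for the measure \eqref{measure}.
\end{proof}

The next lemma is the key step. It says that no disc of one wavelength makes a
significant contribution to $E$.

\begin{lemma}\label{keyLemma}
As $N\to\infty$,
\begin{align*}
Z:=\sup_{|t|\le3/8}\omega(Q_t)\,Y(t)=o(G).
\end{align*}
\end{lemma}

\begin{proof}
Let $Z'$ be the maximum of $(\frac12-|t|)^{2\kappa}\omega(Q_t)Y(t)$ over
$\overline B_{1/2}$, attained at $t_N$. Since $Z\le CZ'$, it suffices to obtain a
contradiction from the assumption that $Z'\ge\epsilon G$ along a subsequence, for
some $\epsilon>0$. Write
\begin{align*}
d_N=\tfrac12-|t_N|,\qquad \ell_N=\ell(t_N),\qquad Y_N=Y(t_N).
\end{align*}
Maximality, \eqref{weights} and \eqref{wavelength} give
\begin{align}\label{growth}
Y(t)\le C\Big(1+\frac{|t-t_N|}{\ell_N}\Big)^{4\kappa}Y_N,\qquad |t-t_N|\le d_N/2 .
\end{align}

\emph{The position of $t_N$.} Let $\varrho=\min(\ell_N,d_N/2)$. On $B(t_N,\varrho)$
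we have $|X|\le C|X(t_N)|$. By \eqref{localX}, there is a disc $B'=B(t_N,c\varrho)$
on which $Y>cY_N$. Then \eqref{weakType} gives $\omega(B')Y_N\le CG$, and hence
\begin{align*}
Z'\le C\,d_N^{2\kappa}\,(\ell_N/\varrho)^{2\kappa}\,\omega(B')\,Y_N
\le C\max(d_N,\ell_N)^{2\kappa}\,G .
\end{align*}
Therefore $d_N$ is bounded below, and $\varrho=\ell_N$.

If $B'\subset\phi(\Sigma_N)$, the second estimate in \eqref{weakType} gives
$Z'\le Cw_N(\Sigma_N)G=o(G)$. So for large $N$ there is a point
$z_N\in B_1\setminus\Sigma_N$ with $\phi(z_N)\in B'$. This has two consequences.
First, $|t_N|\ge\epsilon_N/2$, so that $N\ell_N^2\to0$. Second, the average of
$|\tau_N-1|$ over every disc containing $z_N$ is at most $\epsilon_N$.

\emph{Blow-up.} Consider
\begin{align*}
H_N(\zeta)=X(t_N+\ell_N\zeta)/X(t_N).
\end{align*}
Along a subsequence, $N\ell_NP'(t_N)/P(t_N)$ tends to some $k\ne0$. Using
$N\ell_N^2\to0$ and \eqref{hBound}, we get
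\begin{align*}
W(t_N+\ell_N\zeta)/W(t_N)\to e^{\re k\zeta}\quad\text{locally uniformly.}
\end{align*}
By \eqref{growth} and \eqref{localX}, a further subsequence of $H_N$ converges,
locally uniformly and weakly in $H^1_{loc}$, to a function $H$ with
\begin{align}\label{limitBound}
H(0)=1,\qquad |H(\zeta)|\le C(1+|\zeta|)^{4\kappa}e^{\re k\zeta}.
\end{align}

We claim that $H$ is harmonic. The matrix $\hat A/\gamma=\phi_*(\tau_NI)$ has
eigenvalues among $1$, $\tau_N\circ\psi$ and $\tau_N^2\circ\psi$. For fixed
$\Lambda\ge1$, the set $\psi(B(t_N,\Lambda\ell_N))$ contains $z_N$ and is comparable
to a disc, so the average of $|\tau_N-1|$ over it tends to zero. By (Q) and
\eqref{hBound}, the rescaled matrices $\hat A(t_N+\ell_N\zeta)/\gamma(t_N)$ tend to
$I$ locally in measure. By \eqref{cellMass}, the rescaled potentials tend to zero in
$L^1_{loc}$. We can therefore pass to the limit in \eqref{equations}, which proves
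the claim.

\emph{Conclusion.} By \eqref{limitBound} and the interior gradient estimate, the
entire functions $e^{-k\zeta}\partial H$ and $e^{-k\zeta}\partial\overline H$ are
polynomials. Since $H\to0$ along the ray on which $k\zeta<0$, integration gives
\begin{align*}
H=p_1e^{k\zeta}+\overline{p_2e^{k\zeta}},\qquad
e^{-\re k\zeta}|H|=\big|p_1+\overline{p_2}\,e^{-2i\im k\zeta}\big| ,
\end{align*}
with polynomials $p_1,p_2$ that are not both zero. Far from the origin, a nonzero
polynomial is bounded below and has small relative variation over one period of the
exponential. Also $|\alpha_1+\alpha_2e^{iy}|\ge\max|\alpha_j|$ for half of the $y$
in a period. Hence there is $c_0>0$ such that $e^{-\re k\zeta}|H|>2c_0$ on at least
a quarter of $B_\Lambda$, for all large $\Lambda$.

Fix such a $\Lambda$. For large $N$ in the subsequence, $Y>c_0Y_N$ on a quarter of
$B(t_N,\Lambda\ell_N)$. By \eqref{weights} and \eqref{weakType},
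\begin{align*}
c\,\Lambda^{2/\kappa}\,\omega(Q_{t_N})\le\omega\big(B(t_N,\Lambda\ell_N)\big)
\le C\,\omega\{Y>c_0Y_N\}\le\frac{CG}{c_0Y_N},
\end{align*}
with constants independent of $\Lambda$. Thus
$\epsilon\le Cc_0^{-1}\Lambda^{-2/\kappa}$, which is false for large $\Lambda$.
\end{proof}

\begin{proposition}\label{structure}
For large $N$ we have $R\ne0$, and $\|E\|_*=o(|R|)$. Moreover, for $|t|\le3/8$,
\begin{align}\label{twoSided}
|X(t)|\le\frac{|R|\,W(t)}{\omega(Q_t)},\qquad \sup_{Q_t}|X|\ge c\,|R|\,W(t).
\end{align}
\end{proposition}

\begin{proof}
Take $N$ so large that $Z\le G$. Fix $t\in\C$, write $Q=Q_t$, and put
\begin{align*}
\mu_j=\int_{2^jQ\cap B_{1/6}}Y\omega,\qquad j\ge1 .
\end{align*}
For $t'\in2^jQ$, \eqref{weights} and \eqref{wavelength} give
$\omega(2^jQ)\le C2^{4\kappa j}\omega(Q_{t'})$. Hence
\begin{align}\label{supY}
Y\le C2^{4\kappa j}Z/\omega(2^jQ)\quad\text{on } 2^jQ\cap B_{1/6},
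\end{align}
and so $\mu_j\le C2^{4\kappa j}Z$. We can also write $\mu_j$ as the integral of the
distribution function of $Y$. We bound that function by $\omega(2^jQ)$ for
$y\le G/\omega(2^jQ)$, and by \eqref{weakType} from there up to the level
\eqref{supY}. This gives $\mu_j\le CjG$.

The density in \eqref{amplitude} satisfies
$|e^{-h}P^{-N}f|\le K\ell\,Y\omega\,1_{B_{1/6}}$. By the $L^s\to L^r$ bound for
$\db^{-1}$, \eqref{weights} and \eqref{supY}, the part of the density in $2Q$
contributes at most $CZ$ to the $L^r$ average of $E$ over $Q$. By
\eqref{wavelength}, the part in $2^jQ\setminus2^{j-1}Q$, for $j\ge2$, contributes at
most $C2^{-j/2}\mu_j$ at each point of $Q$. Altogether,
\begin{align*}
\frac{\|E\|_*}{G}\le C\sum_{j\ge1}2^{-j/2}\min\Big(2^{4\kappa j}\frac ZG,\ j\Big),
\end{align*}
which tends to zero by Lemma \ref{keyLemma} and dominated convergence. Since
$m=R+E$, it follows that $|R|/G\to1$. This proves the first two claims, and the
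upper bound in \eqref{twoSided} follows from Lemma \ref{keyLemma}.

For the lower bound, let $B=c_1Q_t$ with $c_1>0$ so small that $e^hP^N$ differs from
its value at $t$ by a relative error of at most $1/4$ on $B$. The average of $|E|$
over $B$ is $o(|R|)$. So the average of $\partial U$ over $B$ has modulus at least
$|R|W(t)/(2\ell(t))$. By Green's theorem it is at most $\sup_B|U|/(c_1\ell(t))$, and
$|U|\le|X|$.
\end{proof}

\subsection{The critical point}

The upper bound in \eqref{twoSided} loses a power of $N$, which is too much near the
critical point $t=0$. We repair this by running the construction a second time, with
a weight that is large at the critical point found the first time. For this we need
to know that the critical point hardly moves.

\begin{lemma}\label{location}
Let $\phi_0$ and $\phi_1$ be the maps obtained, for the same $\chi_N$, from two
sequences of weights as above. Let $z_j=\phi_j^{-1}(0)$ and $0<\eta<1/2$. Then
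$|\phi_1(z_0)|\le N^{-1/2+\eta}$ for large $N$.
\end{lemma}

\begin{proof}
Let $\varrho$ be the least radius with $\varrho\ge|z_0-z_1|$ such that
\begin{align*}
d_j:=\max_{|z-z_0|\le\varrho}|\phi_j(z)|\ge N^{-1/2+\eta}\quad\text{for both } j=0,1 .
\end{align*}
Since the $\phi_j$ tend to the identity, $\varrho$ and $d_j$ tend to zero. Put
$d=\max(d_0,d_1)$. It suffices to prove the claim along a subsequence of any given
subsequence. So by (Q) we may assume that
\begin{align*}
\phi_j(z_0+\varrho\zeta)/d_j\to\varphi_j(\zeta)\quad\text{locally uniformly},\qquad
d_j^2/d^2\to\beta_j ,
\end{align*}
where the $\varphi_j$ are homeomorphisms of $\C$ and $\max(\beta_0,\beta_1)=1$. Then
\begin{align}\label{limitPhase}
d^{-2}\log\big|P(\phi_j(z_0+\varrho\zeta))\big|\to-\beta_j\re\varphi_j(\zeta)^2 .
\end{align}

We apply the lower bound in \eqref{twoSided} for $\phi_0$ and the upper bound for
$\phi_1$, together with \eqref{cellMass} and \eqref{hBound}. For each
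$z=z_0+\varrho\zeta$ we obtain a point $z'=z_0+\varrho\zeta'$ with
$|\phi_0(z')-\phi_0(z)|\le N^{-1/2}$ and
\begin{align*}
|R_0|\,|P(\phi_0(z))|^N\le N^C|\chi_N(z')|\le N^{2C}|R_1|\,|P(\phi_1(z'))|^N .
\end{align*}
Here $R_0$ and $R_1$ are the constants in \eqref{amplitude} for the two
constructions. As $N^{-1/2}=o(d_0)$, we have $\zeta'\to\zeta$. The same holds with
the indices exchanged. Take logarithms, divide by $Nd^2\ge N^{2\eta}$ and use
\eqref{limitPhase}. We find that
\begin{align*}
\beta_0\re\varphi_0^2-\beta_1\re\varphi_1^2\quad\text{is constant}.
\end{align*}
Hence both $\beta_j$ are positive, and the functions $\re\varphi_j^2$ have the same
level sets. The point $\varphi_j^{-1}(0)$ is the only one near which a level set of
$\re\varphi_j^2$ is not an arc. So $\varphi_1^{-1}(0)=\varphi_0^{-1}(0)=0$.

This means that $|z_0-z_1|=o(\varrho)$ and $|\phi_1(z_0)|=o(d_1)$. The first relation
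and the minimality of $\varrho$ give $\min(d_0,d_1)=N^{-1/2+\eta}$. Since $d_0$ and
$d_1$ are comparable, the second relation proves the lemma.
\end{proof}

\begin{proposition}\label{improved}
Given $\delta>0$, there are $\eta>0$ and a choice of weights $w_N$ such that, for
large $N$,
\begin{align*}
|X(t)|\le N^\delta\,|R|\,W(t)\quad\text{for } |t|\le N^{-1/2+\eta}.
\end{align*}
\end{proposition}

\begin{proof}
Run the construction with the weight $w$ of \eqref{firstWeight}, and let $z_0$ be as
in Lemma \ref{location}. Run it again with $w_N=w+|z-z_0|^{\eta-2}$, and let
$\phi,\psi,\omega$ refer to this second construction.

Let $B=B(0,2N^{-1/2+\eta})$ and $D=\diam\psi(B)$. By Lemma \ref{location},
$z_0\in\psi(B)$. For $|t|\le N^{-1/2+\eta}$ we have $Q_t\subset B$ and
$\ell(t)\ge N^{-1/2-\eta}/2$. By (Q), $D\ge cN^{-C}$ and
$|\psi(Q_t)|\ge cN^{-C\eta}D^2$, where $C$ depends only on $K$. Therefore
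\begin{align*}
\omega(Q_t)\ge D^{\eta-2}|\psi(Q_t)|\ge cN^{-2C\eta}.
\end{align*}
Choosing $\eta$ with $2C\eta<\delta$, the claim follows from \eqref{twoSided}.
\end{proof}

\section{Proof of Theorem \ref{formulaTheorem}}\label{proofFormula}

Let $u$ be a solution near $[-1,1]$ and let $\tilde u=u\circ\psi$. By (E) and (Q),
there is $\alpha_0>0$, depending only on $K$ and $p$, such that
\begin{align}\label{uRegularity}
\osc_B\tilde u+\|\nabla\tilde u\|_{L^2(B)}\le C_u\,\varrho^{\alpha_0}
\end{align}
for all discs $B$ of radius $\varrho$ in a fixed neighborhood of $[-1,1]$. We use the
weights of Proposition \ref{improved} with $\delta=\alpha_0/4$, a choice that does
not depend on $u$. Put
\begin{align*}
\rho=N^{-1/2},\qquad T=\{|\re t|<1/4,\ 0<\im t<\rho\},\qquad \Theta=\rho\,|Re^{h(0)}| .
\end{align*}
With $e_2=(0,1)$, we define
\begin{align*}
c_N=\frac1\rho\int_T\hat A\nabla X\cdot e_2 .
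\end{align*}
We will show that $\Fl_N(u)=\tilde u(0)c_N+o(\Theta)$ and that $|c_N|\ge c\,\Theta$.
Since $\psi(0)\to0$, this proves the theorem.

\emph{The ends of the path.} The functions $P^{-N}\partial X$ and
$P^{-N}\partial\overline X$ are holomorphic and bounded in $|t|>1/6$. On $|t|=1/5$
they are at most $N^C|R|$, by \eqref{twoSided}, \eqref{cellMass} and the gradient
estimate for harmonic functions. By the maximum principle,
\begin{align*}
|\nabla X|\le N^C|R|\,|P|^N\quad\text{for } |t|\ge1/5 .
\end{align*}
On the segments from $\pm1/4+iy$ to $\pm1$, with $0\le y\le\rho$, we have
$|P|\le1-c$. Since $X(\pm1)=0$, it follows that
\begin{align}\label{ends}
|X|+|\nabla X|\le Ce^{-cN}\Theta\quad\text{on these segments.}
\end{align}
Near them, $\tilde u$ is harmonic and uniformly bounded. We compute the flux in the
variable $t$, along the broken line through $-1$, $-1/4+iy$, $1/4+iy$ and $1$, and
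we average over $0<y<\rho$. This gives
\begin{align}\label{fluxAverage}
\Fl_N(u)=\frac1\rho\int_T\big(\tilde u\,\hat A\nabla X-X\hat A\nabla\tilde u\big)\cdot e_2
+o(\Theta).
\end{align}

\emph{The error.} Cover $T$ by the discs $T_j=B(j\rho,2\rho)$ with
$|j|\le1+1/(4\rho)$. On $2T_j$ we have
\begin{align}\label{gaussian}
|P|^N\le Ce^{-j^2/2},\qquad |h-h(0)|+|\log\gamma-\log\gamma(0)|\le o(1)(1+|j|),
\end{align}
the second by \eqref{hBound}. We use Proposition \ref{improved} when
$|j|\le N^\eta-4$. For larger $|j|$ we use \eqref{twoSided}, whose polynomial loss
is absorbed by the Gaussian factor. Together with \eqref{localX}, this gives
\begin{align*}
\sup_{T_j}|X|+\|\nabla X\|_{L^2(T_j)}\le CN^\delta e^{-j^2/4}\,\Theta
\end{align*}
for all $j$. By \eqref{fluxAverage}, the Cauchy--Schwarz inequality and
\eqref{uRegularity},
\begin{align*}
|\Fl_N(u)-\tilde u(0)c_N|
&\le C\sum_j\Big(\sup_{T_j}|\tilde u-\tilde u(0)|\,\|\nabla X\|_{L^2(T_j)}
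+\sup_{T_j}|X|\,\|\nabla\tilde u\|_{L^2(T_j)}\Big)+o(\Theta)\\
&\le C_uN^\delta\rho^{\alpha_0}\,\Theta+o(\Theta)=o(\Theta).
\end{align*}

\emph{The lower bound.} Let $I=\rho^{-1}\int_T\partial U$. By Proposition
\ref{structure}, the average of $|E|$ over each $T_j$ is $o(|R|)$, uniformly in $j$.
Hence \eqref{amplitude}, \eqref{gaussian} and Cauchy's theorem give
\begin{align*}
I=\frac{Re^{h(0)}}{\rho}\int_TP^N+o(\Theta)
=Re^{h(0)}\int_{-1}^1(1-t^2)^Ndt+o(\Theta),
\end{align*}
so that $|I|=(\sqrt\pi+o(1))\Theta$. On the other hand, by \eqref{ends},
\begin{align*}
2\re I=\frac1\rho\int_0^\rho\big(U(\tfrac14+iy)-U(-\tfrac14+iy)\big)\,dy=o(\Theta).
\end{align*}
Therefore $|\im I|=(\sqrt\pi+o(1))\Theta$. Finally, \eqref{equations} and
\eqref{gaussian} give
\begin{align*}
\re(e^{i\theta}c_N)=\frac1\rho\int_T\gamma\,\nabla U\cdot e_2=-2\gamma(0)\im I+o(\Theta).
\end{align*}
As $\gamma\ge1/K$, we conclude that $|c_N|\ge c\,\Theta$ for large $N$. For the
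finitely many other $N$ we set $c_N=1$. \qed

\section{Proof of Theorem \ref{mainTheorem}}\label{proofMain}

The unique continuation theorem of \cite{A12} requires real coefficients, so we
first derive what we need from Theorem \ref{formulaTheorem}.

\begin{lemma}\label{support}
Let $L$ be a scalar operator, and let $\Gamma$ be compact and convex, possibly empty.
If $w\in H^1(\C)$ has compact support and $Lw=0$ outside $\Gamma$, then $w=0$ outside
$\Gamma$.
\end{lemma}

\begin{proof}
Let $x\notin\Gamma$. Choose a line through $x$ that misses $\Gamma$, and take $a,b$
far away on this line, with midpoint $x$. The line lies in an open half-plane where
$w$ is a solution. So $\Fl_N(w)$ can be computed along a semicircle from $a$ to $b$,
near which $w=0$. Hence $\Fl_N(w)=0$ for all $N$, and $w(x)=0$ by Theorem
\ref{formulaTheorem}.
\end{proof}

The following Runge property is obtained by the duality argument of Lax \cite{L56}.

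\begin{lemma}\label{runge}
Let $L$ be a scalar operator and $B$ a disc. Every solution in a neighborhood of
$\overline B$ is a limit in $L^2(B)$ of entire solutions. In particular, at each
point some entire solution is nonzero.
\end{lemma}

\begin{proof}
Let $D\supset\overline B$ be a disc. Suppose that $f\in L^2(B)$ satisfies $\int fu=0$
for all solutions $u\in H^1(D)$. The operator $L:H^1(D)\to H^{-1}(D)$ has closed
range, because its restriction to $H^1_0(D)$ is Fredholm. By the closed range
theorem, there is $w\in H^1_0(D)$ with $\E(w,v)=\int fv$ for all $v\in H^1(D)$.
Extended by zero, $w$ solves $Lw=f$ in $\C$, so it vanishes outside $\overline B$ by
Lemma \ref{support}. Then $\int fu=\E(w,u)=0$ for every solution $u$ near
$\overline B$. By the Hahn--Banach theorem, such a $u$ can be approximated by
solutions in $D$. Repeating this along an exhaustion of $\C$ by discs, with summable
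errors, gives entire solutions. The last claim follows from (E).
\end{proof}

The next lemma shows that the solutions determine the operator. Its proof is
modeled on Peetre's characterization of local operators \cite{P59}.

\begin{lemma}\label{operator}
Let $L_1$ and $L_2$ be scalar operators. Let $g\in W^{1,r_0}_{loc}(\C)$, $r_0>2$, have
no zeros and equal $1$ near infinity. Suppose that $L_1(gu)=0$ for every entire
solution $u$ of $L_2u=0$. Then $g>0$, $\sigma_2=g^2\sigma_1$ and $q_2=g\,L_1g$.
\end{lemma}

\begin{proof}
Let $\tilde\E(u,v)=\E_1(gu,gv)$. By Lemma \ref{runge}, (E) and a partition of unity,
\begin{align}\label{sameSolutions}
\tilde\E(u,\varphi)=0\quad\text{whenever }\varphi\in C^\infty_0
\text{ and } L_2u=0 \text{ near }\supp\varphi .
\end{align}
Let $D$ be a disc on which $L_2:H^1_0(D)\to H^{-1}(D)$ is invertible. Define a bounded
operator $\mathcal T$ on $H^1_0(D)$ by $\E_2(\mathcal T\varphi,v)=\tilde\E(\varphi,v)$.
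If $\varphi,f\in C_0^\infty(D)$ have disjoint supports and $u=L_2^{-1}f$, then
\begin{align*}
\int f\,\mathcal T\varphi=\E_2(u,\mathcal T\varphi)=\tilde\E(u,\varphi)=0
\end{align*}
by \eqref{sameSolutions}. Thus $\supp\mathcal T\varphi\subset\supp\varphi$.

Let $\eta\in C_0^\infty(D)$ equal $1$ on a smaller disc $D'$, and put
$\beta=\mathcal T\eta$. Given $\varphi\in C_0^\infty(D')$ and $y\in D'$, let
$\varphi_y=\varphi-\varphi(y)\eta$, which vanishes at $y$. Let $\eta_\epsilon$ be a
standard cutoff, supported in $B(y,2\epsilon)$ and equal to $1$ on $B(y,\epsilon)$.
By the support property and Poincar\'e's inequality,
\begin{align*}
\|\mathcal T\varphi_y\|_{L^2(B(y,\epsilon))}
\le\|\mathcal T(\eta_\epsilon\varphi_y)\|_{L^2}
\le C\epsilon\,\|\eta_\epsilon\varphi_y\|_{H^1}\le C\epsilon^2 .
\end{align*}
Hence $\mathcal T\varphi(y)=\beta(y)\varphi(y)$ at every common Lebesgue point of
$\mathcal T\varphi$ and $\beta$. In other words,
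$\tilde\E(\varphi,v)=\E_2(\beta\varphi,v)$ for $\varphi,v\in C_0^\infty(D')$. Since
$\tilde\E$ is symmetric,
\begin{align*}
\int\sigma_2\,\nabla\beta\cdot(\varphi\nabla v-v\nabla\varphi)=0 .
\end{align*}
Taking for $\varphi$ the product of $v$ and a coordinate function gives
$\int\sigma_2v^2\nabla\beta=0$ for all $v$. So $\beta$ is constant in $D'$.

We have shown that $\tilde\E$ is locally a constant multiple of $\E_2$. The constants
agree on overlapping discs, and near infinity the constant is $1$. Therefore
\begin{align}\label{forms}
\E_1(gu,gv)=\E_2(u,v)\quad\text{for all } u,v\in C_0^\infty(\C).
\end{align}
Take $u=e^{i\xi\cdot z}\varphi$ and $v=e^{-i\xi\cdot z}\varphi$, and let
$|\xi|\to\infty$. This gives $g^2\sigma_1=\sigma_2$. So $g^2>0$, and by continuity
$g>0$. Taking $u=1$ on the support of $v$ gives $g\,L_1g=q_2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainTheorem}]
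Suppose that the Cauchy data agree. Call $(u_1,u_2)$ a \emph{pair} if $u_j$ is an
entire solution for $L_j$ and $u_1=u_2$ outside $\Omega$. Pairs form a linear space.
Every entire solution of either equation belongs to a pair: inside $\Omega$, replace
it by a solution of the other equation with the same Cauchy data.

Let $\Phi_j$ be the quasiconformal map that takes $A_j/\sqrt{\det A_j}$ to $I$,
normalized by $\Phi_j(z)=z+O(1/z)$. It is conformal outside $\overline\Omega$, and it
transforms $L_j$ into a scalar operator $L_j'$. Put $F=\Phi_2^{-1}\circ\Phi_1$. If
$A_1$ and $A_2$ are proportional, then $F$ is the identity.

\emph{The solutions agree up to a factor.} Fix $x\in\C$, and let $a=x-\Lambda$ and
$b=x+\Lambda$ with $\Lambda$ large. Then $L_j'$ satisfies \eqref{far} for the points
$\Phi_j(a)$, $\Phi_j(b)$ and their midpoint $x_j$. By Lemma \ref{existence} there is a
nonzero entire solution $\chi_N^1$ for $L_1$ satisfying \eqref{conditions}. Complete
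it to a pair $(\chi_N^1,\chi_N^2)$. By Lemma \ref{support}, $\chi^1_N$ does not have
compact support, so $\chi_N^2\not\equiv0$. Thus Theorem \ref{formulaTheorem} applies
to $L_j'$ and $\chi_N^j\circ\Phi_j^{-1}$, for both $j$.

For a pair $(u_1,u_2)$, the flux of $u_j$ and $\chi_N^j$ from $a$ to $b$ can be
computed outside $\overline\Omega$, so it does not depend on $j$. Call it
$\Fl_N(u)$, and write $u_j'=u_j\circ\Phi_j^{-1}$. Then
$\Fl_N(u)/c_N^j\to u_j'(x_j)$. For two pairs we obtain
\begin{align*}
u_1'(x_1)\,v_2'(x_2)=\lim_{N\to\infty}\frac{\Fl_N(u)\,\Fl_N(v)}{c_N^1\,c_N^2}
=v_1'(x_1)\,u_2'(x_2).
\end{align*}
As $\Lambda\to\infty$, both $x_1$ and $x_2$ tend to $x$. Hence $u_1'v_2'=v_1'u_2'$ in
$\C$. By Lemma \ref{runge} and linearity, for each point there is a pair such that
neither $v_1'$ nor $v_2'$ vanishes there. The quotients $v_1'/v_2'$ therefore define a
function $g'\in W^{1,r_0}_{loc}(\C)$ with no zeros such that
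\begin{align}\label{factor}
u_1'=g'u_2'\quad\text{for every pair.}
\end{align}

\emph{The exterior.} Put $g=g'\circ\Phi_1$, which is continuous and in $H^1_{loc}$.
For $z\notin\overline\Omega$ we have $u_1(z)=u_2(z)$, so \eqref{factor} gives
\begin{align*}
u(\Phi_2(z))=g(z)\,u(\Phi_1(z))\quad\text{for every entire solution $u$ of } L_2'u=0 .
\end{align*}
Suppose that $\Phi_1(z)$ and $\Phi_2(z)$ lie in a disc whose closure misses
$\Phi_2(\overline\Omega)$. By Lemma \ref{runge}, the identity then holds for all
harmonic polynomials $u$, so $g(z)=1$ and $F(z)=z$. This applies for large $|z|$, and
also near any fixed point of $F$ in $\C\setminus\overline\Omega$. Since that set is
connected, $F(z)=z$ and $g(z)=1$ for all $z\notin\Omega$.

Now Lemma \ref{operator} applies to $L_1'$, $L_2'$ and $g'$. Pulling its conclusion
back by $\Phi_1$ and $\Phi_2$ gives $g>0$ and \eqref{gauge}.

\emph{The converse.} Suppose that \eqref{gauge} holds. By (E), $g$ lies in
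$W^{1,r_0}_{loc}$ for some $r_0>2$. So $u\mapsto g\,(u\circ F)$ is an automorphism of
$H^1_{loc}(\C)$ that does not change $u$ outside $\Omega$. By the identity
\begin{align*}
\E_1(gu,gv)=\int g^2A_1\nabla u\cdot\nabla v+\E_1(g,guv)
\end{align*}
and \eqref{gauge}, it carries $\E_2$ to $\E_1$. The two forms coincide outside
$\Omega$, so the same is true of their parts over $\Omega$. The map therefore takes
solutions in $\Omega$ to solutions in $\Omega$ with the same Cauchy data, and so does
its inverse.
\end{proof}

\begin{proof}[Proof of Corollary \ref{mainCorollary}]
By Theorem \ref{mainTheorem}, with $F$ the identity,
\begin{align}\label{scalarGauge}
\sigma_2=g^2\sigma_1,\qquad q_2=g^2q_1-g\dv(\sigma_1\nabla g),
\end{align}
where $g>0$ and $g=1$ outside $\Omega$. It suffices to show that $g=1$. In case (i)
this is immediate. In case (iii) it follows from $\im q_2=g^2\im q_1$. In case (ii),
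the compactly supported function $w=g-1$ solves
\begin{align*}
-\dv(\sigma_1\nabla w)+q_1(1+1/g)\,w=0 ,
\end{align*}
so it vanishes by Lemma \ref{support}.

For the last statement, $g=\sqrt{\sigma_2/\sigma_1}$ is the same at both frequencies.
The real part of \eqref{scalarGauge} reads
$g\dv(\sigma_1\nabla g)=k^2(n_2-g^2n_1)$. As this holds for two values of $k^2$, both
sides vanish. Hence $g=1$ by the maximum principle, and \eqref{scalarGauge} gives
$\sigma_1=\sigma_2$, $n_1=n_2$ and $\mu_1=\mu_2$.
\end{proof}

\end{document}
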